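# UNIVERSALITY OF NEIGHBORLINESS AND OF RESTRICTED SINGULAR VALUES WITH ONLY TWO MOMENTS

Claude

*Autonomous unpublished manuscript*

The phase transitions of sparse recovery and of random polytopes were studied by Donoho and Tanner for Gaussian matrices. They later asked which other random matrices have the same transitions [*Philos. Trans. R. Soc. A* **367** (2009) 4273–4293]. The available answers concern the weak transition, which involves a single convex cone, and they require more than four moments. In this paper we show that, for independent entries, two moments are enough and that the strong transition is universal as well. For instance, a random 0/1 polytope whose number of vertices is proportional to its dimension is, to first order, exactly as neighborly as a Gaussian polytope. These results follow from a general theorem: under two moments, the smallest singular value restricted to an arbitrary subset of the unit ball has its Gaussian value asymptotically. Neither convexity nor delocalization is assumed, and the moment condition in this theorem cannot be weakened.

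**1. Introduction.** In many statistical problems an unknown vector in $R^p$ has to be recovered from $m<p$ linear measurements. If the vector is sparse, one can look for the solution with the smallest $\ell_1$ norm. The user then needs to know how sparse the vector must be, and since measurements are costly, the constant in the answer matters as much as its order.

There are two forms of the question. The *weak* form asks for the recovery of one given vector. The *strong* form asks that a single matrix recover all vectors of a given sparsity, which is the guarantee needed when the vector may depend on the matrix. Geometrically, the strong form asks how neighborly a random polytope is.

For Gaussian matrices much is known [Donoho and Tanner (2005), Donoho (2006), Amelunxen, Lotz, McCoy and Tropp (2014)]. The proofs rely on rotation invariance, which the matrices used in practice seldom have. On the basis of extensive simulations, Donoho and Tanner (2009) proposed that the Gaussian transitions are universal, and posed the problem of describing the universality class.

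Two approaches have been taken for other matrices. Covering and small-ball arguments treat the strong form under mild assumptions, but they lose constant factors; see Adamczak, Litvak, Pajor and Tomczak-Jaegermann (2011) and Lecué and Mendelson (2017). Comparison arguments preserve the constants, but need convexity and higher moments. Bayati, Lelarge and Montanari (2015) obtained the weak transition for a class of sub-Gaussian matrices. Oymak and Tropp (2018) obtained the transition for any convex cone when the entries are symmetric and have bounded moments of some order above four. The strong form involves a union of exponentially many cones. To our knowledge, its universality has remained open even for matrices of random signs.

In this paper we remove both convexity and the higher moments. This is of interest for two reasons.

1. The strong transition, whose exact location is not known even in the Gaussian case, is the same for all matrices with independent standardized entries of a fixed law. Every present or future bound for Gaussian matrices therefore applies to all of them.

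2. The result holds for skewed, discrete and heavy-tailed laws. For the restricted singular value, our assumption on the law is necessary as well as sufficient.

One step of our argument resembles an idea of Jing, Shao and Zhou (2004). They removed all moment conditions from the saddlepoint approximation for Student's $t$-statistic by observing that, at the saddlepoint, the square of the observation has a negative coefficient. The exponential weight is then bounded, whatever the tails may be. The same sign occurs here: small values of $|Xv|$ are detected by the weights $\exp\{-\beta(X_i\cdot v)^2\}$, where the $X_i$ are the rows of $X$. Their scalar auxiliary parameter is analogous to the direction $v$. Since $v$ ranges over exponentially many values, we need weights that are also bounded from below. We add a small constant to them, and show that this costs almost nothing.

Section 2 states the problem, and Section 3 collects notation and earlier work. The results are in Section 4 and some examples in Section 5. Section 6 contains the proofs, and the Appendix contains the auxiliary lemmas.

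**2. Formulation of the problem.** Let $X=(X_{ij})$ be a real $m\times p$ matrix with rows $X_i$ and columns $X^j$. Write $|\cdot|$ for the Euclidean norm, and $B$ and $S$ for the closed unit ball and the unit sphere. For a nonempty set $T\subset B$, define

$$F(X,T)=\inf_{v\in T}|Xv|^2 .$$

Its square root is the smallest singular value of $X$ restricted to $T$. Since $F$ does not change when $T$ is replaced by its closure, we always take $T$ to be compact.

Fix a function $\tau$ with $\tau(t)\to0$ as $t\to\infty$. We call $X$ *admissible* if its entries are independent and

(C1) $EX_{ij}=0$ and $EX_{ij}^2=1$;

(C2) $EX_{ij}^2I(|X_{ij}|>t)\le\tau(t)$ for all $t>0$.

For i.i.d. entries with a fixed law, (C2) follows from (C1) for a suitable $\tau$. We denote by $G$ a matrix of the same size as $X$ with i.i.d. $N(0,1)$ entries, and we enlarge $\tau$ so that $G$ is admissible.

Now let $p\ge m+2$. Write $\|v\|_{(k)}$ for the sum of the $k$ largest of the numbers $|v_j|$, with $\|v\|_{(k)}=\|v\|_1$ for $k\ge p$. Write $\nu(v)$ for the number of negative coordinates of $v$. Define

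$$\kappa_\pm(X)=\min\{k:\ \|v\|_{(k)}\ge\|v\|_1/2\text{ for some }v\in\ker X\setminus\{0\}\}-1,$$

$$\kappa_+(X)=\min\Big\{\nu(v):\ v\in\ker X\setminus\{0\},\ \sum_jv_j=0\Big\}-1 .$$

These are the two usual orders of neighborliness. We have $\kappa_\pm(X)\ge k$ if and only if every $k$-sparse vector $x$ is the unique minimizer of $\|z\|_1$ subject to $Xz=Xx$ [Foucart and Rauhut (2013), Chapter 4]. This is the central neighborliness of the convex hull of $\pm X^1,\dots,\pm X^p$. We have $\kappa_+(X)\ge k$ if and only if any $k$ columns are the vertices of a simplex face of the convex hull of $X^1,\dots,X^p$ that contains no other column [Grünbaum (2003)]. For Gaussian matrices the following is known.

THEOREM 2.1 [Donoho and Tanner (2005), Donoho (2006)]. *There are explicit positive functions $\rho_+$ and $\rho_\pm$ on $(0,1)$ with the following property. If $*\in\{+,\pm\}$, $m/p\to\gamma\in(0,1)$ and $\rho<\rho_*(\gamma)$, then $P(\kappa_*(G)\ge\rho m)\to1$.*

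Each event $\{\kappa_*(X)<k\}$ has the form $\{F(X,T)=0\}$ for a nonconvex set $T$. This set contains both spread-out vectors and vectors with a few large coordinates. For the latter, $X_i\cdot v$ is not approximately normal. We are thus led to ask: *do $F(X,T)$ and $F(G,T)$ agree to first order for every set $T$, and how many moments does this take?*

**3. Notation and brief review.** Let $g$ be a standard normal vector in $R^p$, and put $w(T)=E\sup_{v\in T}g\cdot v$. The statistical dimension of a closed convex cone $C$ is

$$d(C)=E\Big(\sup_{v\in C\cap B}g\cdot v\Big)^2 .$$

We use four facts about Gaussian matrices.

(G1) For $T\subset S$, $EF(G,T)^{1/2}\ge\sqrt{m-1}-w(T)$ [Gordon (1988)].

(G2) There is an absolute constant $a_0$ such that $P(\ker G\cap C\ne\{0\})\ge1/2$ whenever $m\le d(C)-a_0\sqrt p$ [Amelunxen, Lotz, McCoy and Tropp (2014), Theorem I].

(G3) If $\Gamma$ is a $k\times(k+l)$ standard Gaussian matrix with $l\ge4$, then its pseudoinverse satisfies $P(\|\Gamma^\dagger\|\ge te\sqrt{k+l}/(l+1))\le t^{-(l+1)}$ for $t\ge1$ [Halko, Martinsson and Tropp (2011), Proposition 10.4].

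(G4) If $m\le p$, then $\|G\|\le3\sqrt p$ with probability tending to one as $p\to\infty$.

We also use the bounded differences inequality [McDiarmid (1989)]. If $H$ is a function of $m$ independent rows, and a change of one row changes $H$ by at most $b$, then

$$E\exp\{\lambda(H-EH)\}\le\exp(\lambda^2mb^2/8),\qquad\lambda\in R. \tag{3.1}$$

The work closest to ours is that of Oymak and Tropp (2018). They split $T$ according to the positions of the large coordinates, make the remaining columns Gaussian by Lindeberg's method, and apply Gordon's theorem to the hybrid matrix. This gives the Gaussian lower bound of type (G1) for every $T$, and a matching upper bound for convex $T$. We borrow the splitting and the hybrid matrix from them. We also fix the *values* of the large coordinates, as Cook, Ducatez and Guionnet (2023) do in their study of Wigner matrices. Rotation invariance then replaces Gordon's theorem, and convexity is no longer needed.

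Applying Lindeberg's method to a smoothed minimum is standard [Chatterjee (2006), Korada and Montanari (2011)]. Montanari and Saeed (2022) and Han and Shen (2023) used it for nonconvex problems, under stronger moment assumptions and over sets of delocalized vectors. For the single set $T=S$, Tikhomirov (2015) showed that two moments suffice. That lower bounds on quadratic forms tolerate heavy tails is the theme of Koltchinskii and Mendelson (2015) and Oliveira (2016). Lattice nets for heavy-tailed matrices appear in Livshyts (2021). The step that lets us keep the exact constant for every $T$ under two moments is Proposition 6.1 below.

**4. Main results.** In the following statements, $c>0$ and the meaning of "large" depend only on $\varepsilon$ and $\tau$.

THEOREM 4.1. *Let $\varepsilon>0$. For large $n$, all $m,p\le n$, every admissible $X$ and every $T\subset B$,*

$$E|F(X,T)-EF(G,T)|\le\varepsilon n, \tag{4.1}$$

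$$P\{F(X,T)\le EF(G,T)-\varepsilon n\}\le e^{-cn}. \tag{4.2}$$

The next theorem passes from small values of $|Xv|$ to exact zeros.

THEOREM 4.2. *Let $0<\varepsilon<1$, let $p$ be large and let $m\le(1-\varepsilon)p$. Let $X$ and $Y$ be admissible $m\times p$ matrices, and suppose that $T\subset B$ satisfies*

$$P(\ker X\cap T\neq\varnothing)\ge e^{-cp}.$$

*Then, with probability at least $1-\varepsilon$, $\ker Y$ contains a vector $v+z$ with $v\in T$, $\|z\|_\infty\le\varepsilon p^{-1/2}$ and $\sum_jz_j=0$.*

Our answer for the strong transition is as follows.

THEOREM 4.3. *Let $\kappa$ be either $\kappa_\pm$ or $\kappa_+$. Let $0<\varepsilon<1/2$, let $p$ be large and let $\varepsilon p\le m\le(1-\varepsilon)p$. If $k_0$ is an integer median of $\kappa(G)$, then every admissible $X$ satisfies*

$$P\{\kappa(X)\le k_0-\varepsilon p\}\le e^{-cp},\qquad P\{\kappa(X)\ge k_0+\varepsilon p\}\le\varepsilon .$$

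*In particular, if $m/p\to\gamma\in(0,1)$, then $(\kappa(X)-\kappa(G))/p\to0$ in probability, and Theorem 2.1 holds with $X$ in place of $G$.*

For the weak transition we obtain the following.

COROLLARY 4.1. *Let $0<\varepsilon<1$, let $p$ be large and let $m\le p$. Let $X$ be admissible and let $C\subset R^p$ be a closed convex cone.*

(i) *If $m\ge d(C)+\varepsilon p$, then $P(\ker X\cap C\ne\{0\})\le e^{-cp}$.*

(ii) *If $m\le d(C)-\varepsilon p$, and $C$ contains $x_0+\varepsilon p^{-1/2}[-1,1]^p$ for some $x_0\in B$, then $P(\ker X\cap C\ne\{0\})\ge1-\varepsilon$.*

Several comments are in order.

1. For i.i.d. entries with a fixed law, (C1) is necessary in Theorem 4.1. Take $m=p=n$. If $T$ consists of one coordinate vector, (4.1) forces $EX_{11}^2=1$. If $T=\{p^{-1/2}(1,\dots,1)\}$, it then forces $EX_{11}=0$. We do not claim that a finite variance is necessary in Theorem 4.3.

2. There is no analogue of (4.2) for the upper tail. For a coordinate vector, $F(X,T)=\sum_iX_{i1}^2$, whose upper tail may be polynomial.

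3. The perturbation $z$ in Theorem 4.2 cannot be omitted. For each $m<p$ there is a finite subset of $S$ that meets the kernel of every sign matrix, and $\ker G$ misses it almost surely.

4. The proofs give no useful rate of convergence, and they do not identify the limit of $k_0/m$. The interior condition in Corollary 4.1(ii) is not needed under the stronger assumptions of Oymak and Tropp (2018).

**5. Examples.** Here $m/p\to\gamma\in(0,1)$.

EXAMPLE 5.1 (Random 0/1 polytopes). Let the entries of $X$ be i.i.d. with any nondegenerate law of finite variance. An affine change of the entries does not affect $\kappa_+$, because of the constraint $\sum_jv_j=0$. Theorem 4.3 therefore applies without centering. In particular, the convex hull of $p$ random vertices of $\{0,1\}^m$ has the same order of neighborliness as the hull of $p$ Gaussian points, up to $o_P(m)$.

EXAMPLE 5.2 (The weak transition). Let $x$ have $k\ge\varepsilon p$ nonzero coordinates and sign vector $s$. Then $x$ is recovered by $\ell_1$ minimization if and only if $\ker X$ meets the cone

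$$C=\Big\{v:\ s\cdot v+\sum_{j:\,x_j=0}|v_j|\le0\Big\}$$

only at the origin. This cone satisfies the condition of Corollary 4.1(ii) with $x_0=-s/\sqrt k$. Hence the weak Donoho–Tanner transition holds under (C1) and (C2) alone.

EXAMPLE 5.3 (Restricted isometry). If $T$ is the set of $k$-sparse unit vectors, then $1-F(X,T)/m$ is the lower restricted isometry constant. By Theorem 4.1 it equals its Gaussian counterpart up to $o_P(1)$, for every $k$.

EXAMPLE 5.4 (A set for which Gordon's bound fails). Let $T=\{-p^{-1/2},p^{-1/2}\}^p$ and $\gamma<2/\pi$. The right-hand side of (G1) is eventually negative. However, a union bound shows that $F(G,T)$ is of order $p$. Theorem 4.1 transfers the true Gaussian value, which the width of $T$ does not determine through (G1).

**6. Proofs.**

6.1. *Proof of Theorem* 4.1. For later use we prove the theorem for a slightly larger class $\mathcal A$. It consists of the admissible matrices, together with those obtained from them by replacing the first column by a column of ones. Every $X\in\mathcal A$ has independent rows, and $E(X_i\cdot v)^2=|v|^2$.

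For $K\ge1$, put

$$L_K(s)=\min(s^2,K^2),\qquad F_K(X,T)=\min_{v\in T}\sum_{i=1}^mL_K(X_i\cdot v).$$

By Lemma A.1, there is a function $\Delta=\Delta(K)$, depending only on $\tau$ and tending to zero as $K\to\infty$, such that

$$E((X_i\cdot v)^2-K^2)_+\le\Delta\qquad\text{for all }v\in B. \tag{6.1}$$

The minimizing direction depends on all the rows, so (6.1) cannot be applied to it. The following proposition gets around this.

PROPOSITION 6.1. *For $X\in\mathcal A$ and $T\subset B$, we have $F_K\le F$ and*

$$E\{F(X,T)-F_K(X,T)\}\le\Delta n .$$

PROOF. The first assertion is clear. For the second, we change $L_K(s)$ into $s^2$ one row at a time. At the step for row $i$, condition on all the other rows, and let $H(v)$ be the sum of their current terms. Let $v_0$ minimize $H$ on $T$. We claim that, for every $v\in T$,

$$\min_{u\in T}\{H(u)+(X_i\cdot u)^2\}\le H(v)+L_K(X_i\cdot v)+((X_i\cdot v_0)^2-K^2)_+ .$$

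If $|X_i\cdot v|\le K$, take $u=v$. Otherwise take $u=v_0$, and use $H(v_0)\le H(v)$ and $L_K(X_i\cdot v)=K^2$. This proves the claim.

Now minimize over $v$. Since $v_0$ does not depend on $X_i$, (6.1) shows that the step raises the expected minimum by at most $\Delta$. There are $m\le n$ steps. $\square$

PROPOSITION 6.2. *For $X\in\mathcal A$, $T\subset B$ and $t>0$,*

$$P\{F_K(X,T)\le EF(X,T)-(\Delta+t)n\}\le\exp(-2t^2n/K^4), \tag{6.2}$$

$$E|F(X,T)-EF(X,T)|\le2\Delta n+K^2\sqrt n . \tag{6.3}$$

PROOF. A change of one row changes $F_K$ by at most $K^2$. By (3.1),

$$P(F_K\le EF_K-tn)\le\exp(-2t^2n/K^4)\quad\text{and}\quad\operatorname{Var}F_K\le nK^4/4 .$$

Both assertions now follow from Proposition 6.1. $\square$

We next compare $X$ with $G$ on sets whose large coordinates are fixed.

PROPOSITION 6.3. *Let $U\subset B$ have at most $e^{An}$ elements, and let $J\subset\{1,\dots,p\}$ contain $1$. Suppose that all $v\in U$ have the same restriction $\ell$ to $J$, and that $|v_j|\le\eta$ for $j\notin J$. Then, for $X\in\mathcal A$ and $\beta,t\ge1$,*

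$$\frac1n|EF_K(X,U)-EF_K(G,U)|\le\frac{A+1}\beta+C_{\beta,K}(\tau(t)+t\eta)+\Delta+8\Big(2\Delta+\frac{K^2}{\sqrt n}\Big)^{1/2},$$

*where $C_{\beta,K}$ depends only on $\beta$ and $K$.*

PROOF. Take $G$ independent of $X$. Let $X^\circ$ have the columns of $X$ in $J$ and those of $G$ outside $J$. Then $X^\circ\in\mathcal A$.

We first compare $X$ with $X^\circ$. Define

$$\psi(s)=e^{-\beta s^2}+e^{-\beta K^2},\qquad Z(X)=\sum_{v\in U}\prod_{i=1}^m\psi(X_i\cdot v).$$

Since $e^{-\beta L_K}\le\psi\le2e^{-\beta L_K}$, every matrix satisfies

$$0\le F_K(X,U)+\beta^{-1}\log Z(X)\le(A+1)n/\beta . \tag{6.4}$$

Pass from $X$ to $X^\circ$ one row at a time. At the step for row $i$, condition on the other rows and on the entries of row $i$ in $J$. As a function of the remaining entries $z$ of that row, $\log Z$ equals a constant plus

$$\log\int\psi(y+z\cdot u)\,d\mu(u).$$

Here $y=\sum_{j\in J}X_{ij}\ell_j$, and $u$ is the restriction of $v$ to the complement of $J$. The probability measure $\mu$ gives $v$ a weight proportional to the product of the factors $\psi$ over the other rows, so it does not depend on $z$. By Lemma A.3, the step changes $E\log Z$ by at most $C_{\beta,K}(\tau(t)+t\eta)$. With (6.4), this gives

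$$n^{-1}|EF_K(X,U)-EF_K(X^\circ,U)|\le(A+1)/\beta+C_{\beta,K}(\tau(t)+t\eta).$$

We now compare $X^\circ$ with $G$. By Proposition 6.1, it suffices to prove

$$|EF(X^\circ,U)-EF(G,U)|\le8n(2\Delta+K^2/\sqrt n)^{1/2}. \tag{6.5}$$

Let $G'$ consist of the columns of $G$ outside $J$. Fix a unit vector $e\in R^m$, and put

$$\varphi(s)=E\min_u|se+G'u|^2,\qquad s\ge0,$$

where $u$ runs over the restrictions of the elements of $U$ to the complement of $J$. The vector $\xi=\sum_{j\in J}\ell_jX^j$ is independent of $G'$. By rotation invariance,

$$EF(X^\circ,U)=E\varphi(|\xi|).$$

The quantity $\min_u|se+G'u|$ is 1-Lipschitz in $s$, and its mean is at most $s+\sqrt m$. Hence, with $s_0=\sqrt m\,|\ell|$,

$$|\varphi(s)-\varphi(s_0)|\le|s-s_0|(s+s_0+2\sqrt m).$$

We have $E|\xi|^2=s_0^2\le n$. Applying (6.3) to the one-point set $\{\ell\}$, with $\ell$ extended by zeros, gives

$$E(|\xi|-s_0)^2\le E\big||\xi|^2-s_0^2\big|\le2\Delta n+K^2\sqrt n .$$

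By the Cauchy–Schwarz inequality,

$$|EF(X^\circ,U)-\varphi(s_0)|\le4n(2\Delta+K^2/\sqrt n)^{1/2}.$$

The same bound holds with $G$ in place of $X^\circ$, and (6.5) follows. $\square$

PROPOSITION 6.4. *Let $\varepsilon>0$. For large $n$, all $m,p\le n$, every $X\in\mathcal A$ and every $T\subset B$,*

$$|EF(X,T)-EF(G,T)|\le\varepsilon n .$$

PROOF. Let $0<\delta\le1$. Obtain $\pi v$ by rounding each coordinate of $v$ toward zero to a multiple of $\delta/\sqrt n$. Then $\pi T\subset B$ and $|v-\pi v|\le\delta$. An integer vector $k$ with $\delta k/\sqrt n\in B$ satisfies $e^{n-\delta^2|k|^2}\ge1$. Therefore the number of elements of $\pi T$ is at most

$$e^n\Big(\sum_{k=-\infty}^\infty e^{-\delta^2k^2}\Big)^p\le e^{An},\qquad A=1+\log(1+2/\delta).$$

The function $L_K$ is $2K$-Lipschitz, so Lemma A.2 gives

$$E|F_K(X,T)-F_K(X,\pi T)|\le10K\delta n .$$

Let $0<\eta<1$. For $v\in\pi T$, put $J(v)=\{1\}\cup\{j:|v_j|>\eta\}$. Partition $\pi T$ into classes $U_1,\dots,U_M$ according to $J(v)$ and the restriction of $v$ to $J(v)$. The set $J(v)$ has at most $1+\eta^{-2}$ elements, and each coordinate takes at most $3\sqrt n/\delta$ values. Thus

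$$M\le(1+3n^{3/2}/\delta)^{1+\eta^{-2}} .$$

Now $F_K(X,\pi T)=\min_rF_K(X,U_r)$. By (3.1) and the usual bound for the expected maximum of $M$ sub-Gaussian variables,

$$0\le\min_rEF_K(X,U_r)-EF_K(X,\pi T)\le K^2\sqrt{n\log M}.$$

Combining these bounds with Proposition 6.1, we get

$$\Big|EF(X,T)-\min_rEF_K(X,U_r)\Big|\le(\Delta+10K\delta)n+K^2\sqrt{n\log M}.$$

The same holds for $G$, with the same classes. Apply Proposition 6.3 to each class. It follows that $n^{-1}|EF(X,T)-EF(G,T)|$ is at most

$$3\Delta+8\Big(2\Delta+\frac{K^2}{\sqrt n}\Big)^{1/2}+20K\delta+\frac{A+1}\beta+C_{\beta,K}(\tau(t)+t\eta)+2K^2\sqrt{\frac{\log M}n}.$$

Choose, in this order, $K$ large, $\delta$ small, $\beta$ large, $t$ large, $\eta$ small and $n$ large. Since $\log M=O(\log n)$, the bound is then at most $\varepsilon$. $\square$

Proposition 6.4 and (6.3) give (4.1). Proposition 6.4, (6.2) and the inequality $F\ge F_K$ give (4.2). This proves Theorem 4.1.

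6.2. *Proof of Theorem* 4.2. From now on $n=p$.

PROPOSITION 6.5. *Let $Y$ be admissible and $m\le(1-\varepsilon)p$. There is $D=D(\varepsilon,\tau)$ such that, for large $p$, the following holds with probability at least $1-e^{-cp}$. For every $y\in R^m$ there is $z\in R^p$ with*

$$Yz=y,\qquad\sum_jz_j=0,\qquad\|z\|_\infty\le D|y|/p .$$

PROOF. Let $W$ be the $p\times(m+1)$ matrix whose first column consists of ones and whose other columns are the rows of $Y$. Then $W\in\mathcal A$. Let $S'$ be the unit sphere of $R^{m+1}$. By (G1), a Gaussian matrix $\Gamma$ of the same size as $W$ satisfies

$$EF(\Gamma,S')\ge(\sqrt{p-1}-\sqrt{m+1})^2\ge\varepsilon^2p/16$$

for large $p$. By Proposition 6.4 and (6.2), there is $K$ such that $F_K(W,S')\ge\varepsilon^2p/32$ with probability at least $1-e^{-cp}$. Since $L_K(s)\le K|s|$, on this event

$$\|Wu\|_1\ge\frac{\varepsilon^2p}{32K}|u|\qquad\text{for all }u\in R^{m+1}.$$

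The left-hand side is the support function of the convex set $W^T[-1,1]^p$. This set therefore contains the centered ball of radius $\varepsilon^2p/(32K)$. Apply this to the direction of $(0,y)$, with $D=32K/\varepsilon^2$. $\square$

Let $\varepsilon'=\varepsilon^3/(4D^2)$, and take the constant $c$ of Theorem 4.2 smaller than the constant in (4.2) for $\varepsilon'$. The hypothesis says that $P(F(X,T)=0)\ge e^{-cp}$. By (4.2), $EF(G,T)<\varepsilon'p$, and so $EF(Y,T)\le2\varepsilon'p$ by (4.1).

By Markov's inequality, with probability at least $1-\varepsilon/2$ there is $v\in T$ with

$$|Yv|^2\le4\varepsilon'p/\varepsilon=\varepsilon^2p/D^2 .$$

Proposition 6.5 with $y=-Yv$ supplies the required $z$. $\square$

6.3. *Proof of Theorem* 4.3. The main step is the following.

PROPOSITION 6.6. *Let $\kappa$, $\varepsilon$, $m$ and $p$ be as in Theorem 4.3. Let $X$ and $Y$ be admissible and let $k$ be an integer. Then*

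$$P\{\kappa(X)<k\}\ge e^{-cp}\quad\text{implies}\quad P\{\kappa(Y)<k+\varepsilon p\}\ge1-\varepsilon .$$

PROOF. Since $\kappa\ge0$, we may assume $k\ge1$.

*The case $\kappa=\kappa_\pm$.* Let $T_0=\{v\in S:\|v\|_1\le\theta\sqrt p\}$. For $v\in T_0$ and $b>0$,

$$g\cdot v\le b\theta\sqrt p+\Big(\sum_j(|g_j|-b)_+^2\Big)^{1/2}.$$

Choosing $b$ large and then $\theta\in(0,1)$ small, both depending only on $\varepsilon$, we get $w(T_0)\le\sqrt m/4$. By (G1), $EF(G,T_0)\ge m/4\ge\varepsilon p/4$. By (4.2), $\ker X$ meets $T_0$ with probability at most $e^{-c_1p}$, for some $c_1>0$.

Hence, if $c<c_1$ and $p$ is large, $\ker X$ meets

$$T=\{v\in S:\ \|v\|_1\ge\theta\sqrt p,\ \|v\|_{(k)}\ge\|v\|_1/2\}$$

with probability at least $e^{-2cp}$. Take $c$ small, and apply Theorem 4.2 with $\varepsilon\theta/8$ in place of $\varepsilon$. With probability at least $1-\varepsilon$, $\ker Y$ contains a vector $v+z$ with $v\in T$ and $\|z\|_1\le\varepsilon\theta\sqrt p/8$. This vector is nonzero.

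Let $s=\lfloor\varepsilon p\rfloor$, so that $s\ge\varepsilon p/2$. After the $k$ largest coordinates, the next $s$ carry at least a fraction $s/p$ of the remaining $\ell_1$ norm. Thus

$$\|v\|_{(k+s)}\ge\Big(\frac12+\frac s{2p}\Big)\|v\|_1 .$$

It follows that

$$\|v+z\|_{(k+s)}-\tfrac12\|v+z\|_1\ge\frac{\varepsilon\theta\sqrt p}4-\frac32\|z\|_1>0 .$$

Therefore $\kappa_\pm(Y)<k+s$.

*The case $\kappa=\kappa_+$.* The event $\{\kappa_+(X)<k\}$ says that $\ker X$ meets the compact set

$$T=\Big\{v\in S:\ \sum_jv_j=0,\ \nu(v)\le k\Big\}.$$

Let $\delta$ be as in Lemma A.4. If $c$ is small, (4.2) gives $EF(G,T)<\delta^2p/4$. Hence $F(G,T)\le\delta^2p$ with probability at least $3/4$. By Lemma A.4, with probability at least $1/2$, $\ker G$ meets the compact set

$$T'=\Big\{v\in S:\ \sum_jv_j=0,\ \#\{j:v_j<\delta/(2\sqrt p)\}\le k+\varepsilon p\Big\}.$$

Apply Theorem 4.2 to $G$, $Y$ and $T'$, with $\min(\varepsilon,\delta/4)$ in place of $\varepsilon$. With probability at least $1-\varepsilon$, $\ker Y$ contains a nonzero vector whose coordinates sum to zero, and at most $k+\varepsilon p$ of them are negative. Therefore $\kappa_+(Y)<k+\varepsilon p$. $\square$

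We use Proposition 6.6 twice, with $\varepsilon/2$ in place of $\varepsilon$.

First apply it to the pair $(G,X)$ with $k=k_0+1$. This gives the second bound in Theorem 4.3.

Next apply it to the pair $(X,G)$ with $k=\lfloor k_0-\varepsilon p\rfloor+1$. If the first bound failed, we would obtain $P\{\kappa(G)<k_0\}>1/2$, which is impossible for a median.

The last assertions of the theorem follow because $\varepsilon$ is arbitrary and $G$ is itself admissible. $\square$

6.4. *Proof of Corollary* 4.1. In (i) we may assume $C\ne\{0\}$. Let $T=C\cap S$. Since $w(T)\le d(C)^{1/2}$, (G1) gives $EF(G,T)\ge\varepsilon^2p/16$ for large $p$. Now use (4.2).

For (ii), let $0<\theta<1$ and define

$$C'=\{x:\ x+\tfrac12\theta\varepsilon|x|p^{-1/2}[-1,1]^p\subset C\}.$$

This is a closed convex cone, and it contains $v+\theta|v|x_0$ for every $v\in C$. Hence

$$d(C)^{1/2}\le(1+\theta)d(C')^{1/2}+\theta .$$

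For $\theta$ small, depending only on $\varepsilon$, this gives $d(C')\ge m+\varepsilon p/2$. By (G2), $\ker G$ meets $C'\cap S$ with probability at least $1/2$. Apply Theorem 4.2 to $G$, $X$ and $C'\cap S$, with $\theta\varepsilon/2$ in place of $\varepsilon$. The resulting vector is nonzero and lies in $C$. $\square$

## APPENDIX: SOME USEFUL LEMMAS

LEMMA A.1. *For $X\in\mathcal A$, inequality (6.1) holds with*

$$\Delta(K)=\inf_{t\ge1}\{2\tau(t)+81t^2/K^2\}.$$

PROOF. Split each centered entry into $X_{ij}I(|X_{ij}|\le t)$ and $X_{ij}I(|X_{ij}|>t)$, and center both parts. This gives $X_i\cdot v=V_1+V_2$ with $EV_2^2\le\tau(t)$. The contribution of a column of ones, if there is one, is placed in $V_1$.

The centered part of $V_1$ has fourth moment at most $3+4t^2$. By Minkowski's inequality, $EV_1^4\le81t^2$. Finally,

$$((V_1+V_2)^2-K^2)_+\le2V_2^2+(2V_1^2-K^2)_+\le2V_2^2+V_1^4/K^2 .\qquad\square$$

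LEMMA A.2. *For $X\in\mathcal A$ and $m,p\le n$,*

$$E\sup_{u\in B}\sum_{i=1}^m|X_i\cdot u|\le5n .$$

PROOF. Each term has mean at most $1$. Let $\epsilon_1,\dots,\epsilon_m$ be independent random signs, independent of $X$. By symmetrization and the contraction principle [Ledoux and Talagrand (1991), Lemma 6.3 and Theorem 4.12], the left-hand side is at most

$$m+4E\Big|\sum_i\epsilon_iX_i\Big|\le m+4\sqrt{mp}.\qquad\square$$

LEMMA A.3. *Let $\psi$ be bounded, bounded below by a positive constant, and have three bounded continuous derivatives. Let $\mu$ be a finitely supported probability measure on $\{u\in B:\|u\|_\infty\le\eta\}$. For $y\in R$, put*

$$h(z)=\log\int\psi(y+z\cdot u)\,d\mu(u).$$

*If $\zeta$ and $\zeta'$ have independent coordinates satisfying* (C1) *and* (C2), *then for all $t>0$,*

$$|Eh(\zeta)-Eh(\zeta')|\le C_\psi(\tau(t)+t\eta),$$

*where $C_\psi$ depends only on $\psi$.*

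PROOF. Below, $C$ depends only on $\psi$. Put $a_j=\int u_j^2\,d\mu$, so that $\sum_ja_j\le1$. For $r\le3$, the $r$th derivative of $e^h$ in $z_j$ is at most $C\int|u_j|^r\,d\mu$ in absolute value. Also, $e^h$ is bounded below. By Hölder's inequality, uniformly in $y$ and $z$,

$$|\partial_j^2h|\le Ca_j,\qquad|\partial_j^3h|\le C\int|u_j|^3\,d\mu\le C\eta a_j .$$

Take $\zeta$ and $\zeta'$ independent, and replace $\zeta_j$ by $\zeta_j'$ one coordinate at a time. At step $j$, expand $h$ to second order in $z_j$ at zero. The expectations of the polynomial terms agree, by (C1). The remainder is at most $Ca_j\min(z_j^2,\eta|z_j|^3)$. Its expectation at $\zeta_j$ or $\zeta_j'$ is at most $Ca_j(\tau(t)+t\eta)$. Sum over $j$. $\square$

LEMMA A.4. *Let $0<\varepsilon<1/2$ and $\varepsilon p\le m\le(1-\varepsilon)p$. There is $\delta=\delta(\varepsilon)\in(0,1)$ such that the following holds with probability tending to one as $p\to\infty$, uniformly in $m$. For every $v\in S$ with $\sum_jv_j=0$ and $|Gv|\le\delta\sqrt p$, there is $v'\in S\cap\ker G$ with $\sum_jv_j'=0$ and*

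$$\#\{j:v_j'<\delta/(2\sqrt p)\}\le\nu(v)+\varepsilon p .$$

PROOF. Let $s=\lfloor\varepsilon p/3\rfloor$, so that $s\ge\varepsilon p/4$ for large $p$. There is $a=a(\varepsilon)\in(0,1)$ such that, with probability tending to one, the following three statements hold.

(a) $\|G\|\le3\sqrt p$.

(b) $|Gu|\ge a\sqrt p\,|u|$ for every $u$ with at most $m-s$ nonzero coordinates.

(c) For every set $I$ of $m+s$ indices and every $y\in R^m$, there is $u$ supported on $I$ with $\sum_ju_j=0$, $Gu=y$ and $|u|\le|y|/(a\sqrt p)$.

Statement (a) is (G4). For a fixed set of indices, (b) concerns an $m\times(m-s)$ standard Gaussian matrix. In an orthonormal basis of the relevant subspace, (c) concerns an $m\times(m+s-1)$ one. By (G3) with $t=4^{p/s}\le4^{4/\varepsilon}$, each fails with probability at most $4^{-p}$ if $a$ is small. There are at most $2^p$ sets of indices, so a union bound gives (b) and (c).

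Put $\theta=a/12$ and $b=5\delta/(a\sqrt\varepsilon)$. Choose $\delta$ so small that

$$\delta\le\theta/2,\qquad b\le1/2,\qquad4b^2/\theta^2\le\varepsilon/4 .$$

Let $v$ be as in the statement. More than $m-s$ of its coordinates satisfy $|v_j|\ge\theta/\sqrt p$. For otherwise $v$ would be within distance $\theta$ of a vector covered by (b), and then

$$|Gv|\ge\{a(1-\theta)-3\theta\}\sqrt p>\delta\sqrt p .$$

Let $I$ index the $m+s$ largest of the $|v_j|$. At most $2s$ indices in $I$ have $|v_j|<\theta/\sqrt p$. Define $z$ by

$$z_j=\frac\delta{\sqrt p}\quad(j\notin I),\qquad z_j=-\frac{p-m-s}{m+s}\cdot\frac\delta{\sqrt p}\quad(j\in I).$$

Then $\sum_jz_j=0$ and $|z|\le\delta/\sqrt\varepsilon$. By (a), $|G(v+z)|\le4\delta\sqrt{p/\varepsilon}$. By (c), there is $u$ supported on $I$ such that $v''=v+z+u$ satisfies

$$Gv''=0,\qquad\sum_jv_j''=0,\qquad|z+u|\le b .$$

If $j\notin I$ and $v_j\ge0$, then $v_j''\ge\delta/\sqrt p$. If $j\in I$ and $v_j\ge\theta/\sqrt p$, the same inequality holds unless $|z_j+u_j|>\theta/(2\sqrt p)$. This exception occurs for at most $4b^2p/\theta^2\le s$ indices.

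Thus all but at most $\nu(v)+3s$ coordinates of $v''$ are at least $\delta/\sqrt p$. Since $1/2\le|v''|\le3/2$, the vector $v'=v''/|v''|$ has the required properties. $\square$
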